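\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\flux}{flux}
\def\madm{m_{\mathrm{ADM}}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Static limits of mass-minimizing sequences]{Static vacuum limits of Bartnik mass-minimizing sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The direct method for Bartnik's mass-minimization problem needs lower semicontinuity of the ADM mass, which is known, and compactness, which has been missing. We prove compactness outside a bounded region, assuming no symmetry, smallness or curvature bound. For almost every region in a mean-convex foliation of positive scalar curvature, if the Bartnik mass is finite, then some minimizing sequence converges smoothly on a fixed neighborhood of infinity to an asymptotically flat static vacuum metric. The ADM mass of the limit equals the Bartnik mass. The proof uses Ricci flow with surgery to regularize almost minimizers.
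\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a compact Riemannian 3-ball of nonnegative scalar curvature. Its Bartnik mass $m_B(\Omega)$ is the infimum of the ADM mass over the asymptotically flat extensions of $\Omega$ that have nonnegative scalar curvature and satisfy a no-horizon condition \cite{Ba1}. We use Bray's version of that condition \cite{B}: $\partial\Omega$ must be outward-minimizing. Bartnik conjectured that the infimum is realized by a static vacuum metric \cite{Ba1,Ba2}.

With this conjecture in view, Jauregui \cite{J1,J2} and Jauregui and Lee \cite{JL} proved that the ADM mass is lower semicontinuous under local convergence. To use such a theorem one needs a convergent minimizing sequence, and nonnegative scalar curvature gives no local control of the metric. A minimizer is static if it exists \cite{C,AJ}, but it need not exist \cite{MS,AJ}. Static extensions of nearly Euclidean boundary data have been constructed \cite{Mi,An2,AH1}, and An and Huang recently showed that they minimize mass among nearby metrics \cite{AH2}. For general regions, we know of no earlier result that produces a limit of a minimizing sequence on any open set outside $\Omega$.

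We show that a limit exists on a fixed neighborhood of infinity, that it is static vacuum, and that it carries exactly the Bartnik mass.

\begin{thm}
\label{thm_main}
Let $(\Omega,g_\Omega)$ be a compact 3-ball of nonnegative scalar curvature. Suppose that a closed collar of $\partial\Omega$ has positive scalar curvature and is smoothly foliated by spheres $\Sigma_r$, $0\le r\le1$, of positive mean curvature, with $\Sigma_1=\partial\Omega$. Let $\Omega_r$ be the ball bounded by $\Sigma_r$.

For almost every $r$ with $m_B(\Omega_r)<\infty$, there exist an asymptotically flat static vacuum end $(\cE,g_\infty,V)$ and admissible extensions $(M_i,g_i)$ of $\Omega_r$ such that:
\begin{enumerate}[\upshape(a)]
\item $\madm(g_\infty)=m_B(\Omega_r)=\lim_{i\to\infty}\madm(g_i)$;
\item the complement in $(M_i,g_i)$ of a compact set containing $\Omega_r$ is isometric to $(\cE,w_i^4g_\infty)$, where the $w_i$ are $g_\infty$-harmonic and converge uniformly to $1$.
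\end{enumerate}
The conclusion holds at every $r\in(0,1)$ at which $r\mapsto m_B(\Omega_r)$ is differentiable.
\end{thm}

The definitions are recalled in Section \ref{sec_background}. The essential point is that $\cE$ does not depend on $i$. By (b), the $g_i$ converge smoothly on $\cE$. By (a), the loss of mass that semicontinuity permits does not take place.

Strict positivity of the scalar curvature is a mild restriction on the boundary data, that is, on the induced metric and the mean curvature. (See \cite{J3,Mc} for the formulation of $m_B$ in terms of these data.)

\begin{cor}
\label{cor_data}
Let $(\gamma,H)$, with $H>0$, be the boundary data of any 3-ball of nonnegative scalar curvature. For almost every $\xi\in(0,1)$, the pair $(\gamma,\xi H)$ is the boundary data of a 3-ball of nonnegative scalar curvature that either has infinite Bartnik mass or satisfies the conclusion of Theorem \ref{thm_main}.
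\end{cor}

\begin{remark}
Theorem \ref{thm_main} is the part of Bartnik's conjecture that concerns the exterior of a bounded region. It asserts nothing about convergence between $\Omega_r$ and $\cE$, and we do not claim that $g_\infty$ attains the boundary data. The examples of \cite{MS,AJ} show that minimizing sequences can fail to converge up to the boundary. We leave open how far inward the static region extends.
\end{remark}

\section{Motivation and outline}

\subsection{How minimizing sequences degenerate}
An almost minimizer may contain tiny black holes, thin necks and short gravitational waves, since these cost little mass. Mass may also escape to infinity, as in the examples of \cite{J2}. Corvino's gluing theorem \cite{C} makes each term of a minimizing sequence exactly Schwarzschild outside some radius. That radius is uncontrolled, so the gluing gives no limit.

\subsection{The role of Ricci flow}
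Ricci flow preserves the ADM mass and converts Ricci curvature into positive scalar curvature. A conformal change can then remove the scalar curvature and lower the mass. This is the mechanism of Haslhofer's mass-decreasing flow \cite{Has}; see also Li's proof of the positive mass theorem \cite{Li}, and \cite{Wo} for the proposal to approach Bartnik's problem by a flow. The flow of an almost minimizer should therefore create little scalar curvature.

The difficulty is that the flow also alters $\Omega_r$. In Section \ref{sec_flow} we show that the flow at time $t$ still gives an admissible extension if the boundary retreats by a distance $t^{1/2-\sigma}$, with $\sigma$ small. The proof combines Hamilton's estimate for the area of minimal surfaces \cite{Ha} with Gromov's $\mu$-bubbles \cite{G}. Since $m_B(\Omega_r)$ is monotone in $r$, the retreat costs $O(t^{1/2-\sigma})$ in mass for almost every $r$, as in Struwe's monotonicity trick \cite{St}.

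This just fails to give regularity, because one highly curved ball of radius $\sqrt t$ has mass of order $t^{1/2}$. To pass the threshold we splice two time slices. Inside a suitably chosen shell we use the flow at an early time $t$, and outside we use it at a much later time $s$. The cost is governed by $t$ and the gain by $s$. This bounds the exterior integral of scalar curvature at time $s$ by $s^{1/2+\beta}$, with $\beta>0$. An induction on scales (Sections \ref{sec_reg} and \ref{sec_ind}) then gives compactness in $W^{1,p}$ for some $p>3$. In Section \ref{sec_proof} the static potential appears as a Lagrange multiplier.

\section{Background}
\label{sec_background}

All manifolds are three-dimensional. We write $\delta$ for the Euclidean metric, $R$ for scalar curvature and $|S|$ for area. A metric is \emph{nearly Euclidean} in a chart if $\frac9{10}\delta\le g\le\frac{11}{10}\delta$ there.

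An end is \emph{asymptotically flat} (AF) if $R$ is integrable and, in some coordinates $y$ on the exterior of a ball, $g-\delta=O_2(|y|^{-a})$ with $a>1/2$. Its ADM mass is
$$\madm(g)=\frac1{16\pi}\lim_{\rho\to\infty}\int_{|y|=\rho}(\partial_jg_{jk}-\partial_kg_{jj})\frac{y^k}{\rho}\,dA.$$
It is \emph{harmonically flat} if $g=U^4\delta$ near infinity, with $U$ harmonic and $U\to1$. It is \emph{static vacuum} if there is a function $V>0$, tending to $1$ at infinity, with $\Delta V=0$ and $\nabla^2V=V\Ric$. If $w>0$ is harmonic near infinity, with limit $w_\infty>0$, then
\begin{equation}
\label{eqn_mass}
\madm(w^4g)=w_\infty^2\madm(g)-\frac{w_\infty}{2\pi}\flux(w),
\end{equation}
where $\flux(w)$ is the flux of $\nabla w$ through large spheres.

\begin{definition}
An \textbf{admissible extension} of $\Omega_r$ is a smooth AF manifold, diffeomorphic to $\R^3$ and with $R\ge0$, that contains $\Omega_r$ isometrically and in which $\Sigma_r$ is outward-minimizing. The last condition means that every surface enclosing $\Omega_r$ has area at least $|\Sigma_r|$. The \textbf{Bartnik mass} $m_B(\Omega_r)$ is the infimum of the ADM masses of the admissible extensions.
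\end{definition}

Let $X$ be the outward unit normal field of the foliation, so that $H=\Div X>0$ is the mean curvature of the leaves. By the divergence theorem, an admissible extension of $\Omega_r$ is admissible for $\Omega_{r'}$ when $r'<r$. Thus $m_B(\Omega_r)$ is nondecreasing in $r$.

We use two standard facts about sets $E$ that minimize perimeter, or perimeter minus the integral of a bounded function. The first is the \emph{density estimate}. Consider a coordinate ball of radius $a$, centered on $\partial E$ and disjoint from any obstacle, in which $g$ is uniformly equivalent to $\delta$. (If there is a bulk term, assume that $a$ is small.) In the concentric ball of half the radius, $\partial E$ has area comparable to $a^2$ and $E$ has volume comparable to $a^3$. The second is that a least-area enclosure of a smooth ball in an AF $\R^3$ exists and has $C^{1,1}$ boundary \cite{HI}. This boundary is connected, because $E$ and its complement are.

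\begin{lemma}
\label{lemma_buffer}
Let $\Sigma_r$ be outward-minimizing in $(M,g)$. Let $(\tilde M,\tilde g)$ be an AF $\R^3$ with an exterior region $\{|x|\ge\rho\}$ on which $\delta/32\le\tilde g\le2\delta$. Suppose that the inside of $\{|x|=2\rho\}$ is isometric to a domain of $M$, and that $\Omega_r$ lies inside $\{|x|=\rho\}$. If $\rho^2/|\Sigma_r|$ exceeds a universal constant, then $\Sigma_r$ is outward-minimizing in $\tilde M$.
\end{lemma}

\begin{proof}
Let $S$ be a least-area enclosing surface. If $S$ meets $\{|x|=3\rho/2\}$, the density estimate gives $|S|\ge c\rho^2$. If $S$ lies outside that sphere, radial projection gives the same bound. So $S$ lies inside, where the two metrics agree.
\end{proof}

The next lemma trades scalar curvature for mass without changing the inside of a sphere.

\begin{lemma}
\label{lemma_conf}
There are universal positive constants $N,\epsilon,c,C$ with the following property. Let $(M,g)$ be AF, with an exterior region $\{|x|\ge\rho\}$ on which $\delta/2\le g\le2\delta$, and suppose $|\madm(g)|\le\rho$. Let $0<W\le\rho$. Let $P,F\ge0$ be smooth and compactly supported in $\{|x|\ge\rho+W\}$. Suppose that $R\ge P-F$ on $M$ and
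$$\sup P\Big(\int P\Big)^2+\sup F\Big(\int F\Big)^2+\Big(\frac\rho W\Big)^N\frac1\rho\int F\le\epsilon.$$
Then there is a smooth function $w$, equal to $1$ inside $\{|x|=\rho\}$ and harmonic near infinity, such that $|w-1|\le\frac1{100}$, $R(w^4g)\ge0$, and
$$\madm(w^4g)\le\madm(g)+C\Big(\frac\rho W\Big)^N\int F-c\int P\min\Big\{1,\Big(\frac{|x|}\rho-1\Big)^N\Big\}.$$
\end{lemma}

\begin{proof}
We may assume that $P$ and $F$ are not both zero. On $\{|x|\ge\rho\}$ let $G$ be the Dirichlet Green's operator of $-\Delta$, and let $u$ be harmonic, zero on the boundary and $1$ at infinity. Uniform ellipticity gives $G(x,x')\le C/|x-x'|$, $1-u\le C\rho/|x|$ and $\flux(u)\le C\rho$ \cite{LSW}. A Harnack chain then gives $u\ge c\min\{1,(|x|/\rho-1)^{N-1}\}$ for a universal $N$. Put
$$w=1+\tfrac14GF-\tfrac1{16}GP-\kappa u,\qquad\kappa=C_1(\rho/W)^N\rho^{-1}\int F.$$
Since $Gf\le C(\sup f)^{1/3}(\int f)^{2/3}$ for $f\ge0$, we have $|w-1|\le\frac1{200}$ if $\epsilon$ is small. Hence
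$$-8\Delta w+Rw\ge2F-\tfrac12P+(P-F)w\ge0.$$
The mass estimate follows from \eqref{eqn_mass} and $\flux(Gf)=-\int fu$.

On $\{|x|=\rho+W/2\}$ we have $GF\le CW^{-1}\int F$, so $w<1$ there if $C_1$ is large. In the layer $\rho<|x|<\rho+W/2$ the function $w$ is harmonic and $R\ge0$. In this layer replace $w$ by $\phi(w)$, where $\phi$ is smooth, concave and nondecreasing, $\phi(z)=z$ for $z\le1-2\eta$, and $\phi$ is constant for $z\ge1-\eta$. For small $\eta$ the result is smooth, superharmonic in the layer, and constant near $|x|=\rho$. Divide by this constant and extend by $1$. The resulting change in mass tends to $0$ with $\eta$.
\end{proof}

\begin{lemma}
\label{lemma_HF}
The infimum defining $m_B(\Omega_r)$ may be taken over harmonically flat admissible extensions.
\end{lemma}

\begin{proof}
Let $g$ be admissible. The Schoen--Yau density construction (see \cite[Chapter 3]{Lee}) gives harmonically flat metrics $g_j$ with $R\ge0$ that converge to $g$ uniformly and in $C^2_{\rm loc}$, with $\madm(g_j)\to\madm(g)$. Interpolate from $g$ to $g_j$ on a fixed large annulus. The negative part of the scalar curvature tends uniformly to $0$. Apply Lemma \ref{lemma_conf} with $P=0$, and then Lemma \ref{lemma_buffer}.
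\end{proof}

We finish with what we need about Ricci flow with surgery. A set is \emph{unscathed} on a time interval if the flow is defined on it, and untouched by surgery, throughout that interval. Coordinates on such a set are carried along by the flow.

\begin{thm}[\cite{P,KL1,KL2,Lai,CM}]
\label{thm_RF}
Let $g$ be a metric on $S^3$ with $R\ge0$, and let $0<t_*<1<\ell$. There is a Ricci flow with surgery on $[0,\ell^2]$ starting at $g$, with $R\ge0$ and $|\Rm|\le C(R+1/t)$, that has the following properties. Its surgery necks may be taken as thin and as long, relative to their radii, as we please. The constants do not depend on $g$, $t_*$ or $\ell$.
\begin{enumerate}[\upshape(i)]
\item Suppose an initial ball $B(z,a)$, with $a^2\ge t_*$, has $|\Rm|\le a^{-2}$ and volume at least $a^3$. Then $B(z,\epsilon a)$ is unscathed, with $|\Rm|\le(\epsilon a)^{-2}$, up to time $\min\{\epsilon^2a^2,\ell^2\}$.
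\item Let $v\in[1/\ell,1]$, $t\ge t_*$ and $a=c_v\sqrt t$. Suppose a ball $B(z,a)$ at time $t$ has $|\Rm|\le a^{-2}$ and volume at least $va^3$. Then $B(z,a/4)$ is unscathed on $[t-c'_va^2,t]$, with $|\Rm|\le C_v/t$ there. One may take $c_v\to0$ as $v\to0$.
\item Let $a=\ell/2$. Suppose a ball $B(z,a)$ at time $\ell^2$ has volume at least $a^3$ and is unscathed on $[\ell^2-a^2,\ell^2]$, with $|\Rm|\le a^{-2}$. Then for $1\le A\le\ell$, at time $\ell^2$, we have $|\nabla R|\le CR^{3/2}$ at all points of $B(z,Aa)$ where $R\ge C_Aa^{-2}$.
\end{enumerate}
\end{thm}

To extract this from the references, multiply $g$ by a large constant, so that it is normalized and $t_*$ becomes a large time, and take the surgery parameter small. The bound on $|\Rm|$ is Hamilton--Ivey pinching. Items (ii) and (iii) are Corollary 6.8 and Proposition 6.3(b) of \cite{P}, proved in detail in \cite{KL1}. Item (i) is pseudolocality for singular Ricci flows (\cite[Theorem 6.1]{Lai}, \cite[Theorem 2.4]{CM}). It passes to flows with surgery because these subconverge to a singular Ricci flow, smoothly on regions of bounded curvature, as the surgery parameter tends to zero \cite{KL2}.

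\section{Ricci flow of an admissible extension}
\label{sec_flow}

\subsection{The setup}
Fix $\bar r\in(0,1)$ at which $m_B(\Omega_r)$ is differentiable. By monotonicity, almost every $r$ with $m_B(\Omega_r)<\infty$ is of this kind. Let $\sigma\in(0,\frac1{10})$ be the universal constant chosen in \eqref{eqn_exp} below, and put
$$d(t)=t^{1/2-\sigma},\qquad t_i=4^{-i}.$$

For large $i$ there is $r_i\in[\bar r+5d(t_i),\bar r+10d(t_i)]$ such that
\begin{equation}
\label{eqn_lip}
m_B(\Omega_{r_i})-m_B(\Omega_{r_i-a})\le Ka\qquad(0<a<r_i),
\end{equation}
with $K$ independent of $i$. For $a\ge10d(t_i)$ this follows from differentiability at $\bar r$. For smaller $a$ it concerns only an interval on which $m_B$ increases by $O(d(t_i))$. By the weak-type maximal inequality, it then fails on a set of values $r_i$ of measure $O(d(t_i)/K)$, so any large $K$ works.

Let $t_*=t_i^2$ and $r(t)=r_i-5d(t)$. Choose a harmonically flat admissible extension $g$ of $\Omega_{r_i}$ with $\madm(g)<m_B(\Omega_{r_i})+t_*$. We mostly suppress $i$, and always assume it is large. \emph{Constants implied by $\lesssim$ and $O(\cdot)$ depend only on $\Omega$, the foliation and $\bar r$, unless we say otherwise.}

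Choose a large power of two $\ell\ge i$, as required in Lemma \ref{lemma_top}, and then a much larger number $L$. Write $g=U^4\delta$ in coordinates $y$ near infinity. Replace $U$ by $U-1+\phi_L$, where $\phi_L>0$ is smooth, radial and superharmonic, equal to $1$ for $|y|\le4L$, and a multiple of $1/|y|$ for $|y|\ge8L$. By inversion, this closes $g$ up to a smooth metric on $S^3$ with $R\ge0$. Run the flow of Theorem \ref{thm_RF}.

By (i) and Shi's estimates, a region $A_1\ell\le|y|\le2L$ is unscathed, with $|\nabla^j\Rm|\le C_j|y|^{-2-j}$. Here $A_1$ is universal. Keep only the component containing this region; it is a 3-sphere. Restore the original end by interpolating from $g(\tau)$ to $g$ on $L/2\le|y|\le L$. On $L/8\le|y|\le L$ the resulting scalar curvature is $O(L^{-4})$, with a constant depending on $\ell$. So Lemma \ref{lemma_conf}, with $\rho=W=L/4$, removes its negative part at a cost $o(1)$ as $L\to\infty$.

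We obtain AF manifolds $(M_\tau,g(\tau))$, diffeomorphic to $\R^3$, with $R\ge0$ and
\begin{equation}
\label{eqn_slice}
\madm(g(\tau))\le m_B(\Omega_{r_i})+t_*.
\end{equation}
They agree with the flow inside $\{|y|=L/4\}$. Curvature bounds and integrals of $R$ below refer to that part. On $|y|\ge L/8$ the metric is $o(1)$-close to $\delta$, and on $L/8\le|y|\le L/4$ both the curvature and $\int R$ are $o(1)$. Since $L$ is chosen last, this far region needs no further attention.

By \eqref{eqn_lip} and \eqref{eqn_slice}, for all $\tau$ and all small $t\ge t_*$,
\begin{equation}
\label{eqn_excess}
\madm(g(\tau))-m_B(\Omega_{r(t)})\lesssim d(t).
\end{equation}

\begin{prop}
\label{prop_adm}
There is $t_0>0$, independent of $i$, with the following property. Let $t\in[t_*,t_0]$ and $d=d(t)$. Then $\Omega_{r_i-d}$ is unscathed on $[0,t]$, it lies in $M_t$, and
\begin{equation}
\label{eqn_close}
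\|g(\tau)-g_\Omega\|_{C^2(\Omega_{r_i-d})}\lesssim\tau\qquad(0\le\tau\le t).
\end{equation}
There is a metric $g'(t)$ on $M_t$, which differs from $g(t)$ only on $\Omega_{r_i-3d}$ and only by $O(t)$, such that $(M_t,g'(t))$ is an admissible extension of $\Omega_{r(t)}$.
\end{prop}

The proof occupies the rest of this section.

\subsection{Restoring the region}
By Theorem \ref{thm_RF}(i) and Shi's estimates with initial derivative bounds \cite[Chapter 3]{MoT}, $\Omega_{r_i-d}$ is unscathed on $[0,t]$, and $|\partial_\tau^n\partial^jg|\le C_{n,j}d^{-j-2n}$ there in fixed charts. At $\tau=0$ these derivatives are bounded in terms of $g_\Omega$. Since $t/d^2=t^{2\sigma}$, Taylor's formula in $\tau$, to a high fixed order, gives \eqref{eqn_close}.

Let $g'(t)$ equal $g_\Omega$ on $\Omega_{r_i-4d}$ and $g(t)$ outside $\Omega_{r_i-3d}$, with a cutoff in between. On $\Omega_{r_i-d}$ it differs from $g_\Omega$ by $O(t/d^2)$ in $C^2$. So for small $t_0$ it has $R\ge0$, and the leaves there remain mean-convex.

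Fix $r_-<\bar r$ close to $\bar r$. There is $c_0>0$ such that
\begin{equation}
\label{eqn_collar}
R(g(t))\ge c_0\quad\text{on the collar }\{r_-\le r\le r_i-d(t)\}.
\end{equation}

\subsection{Evolution of enclosing area}
Put $r_1=r_i-3d$ and $d_1=t^{1/2-\sigma/2}$, and let $f(z)=1/(1+e^z)$. Let $\zeta(r)$ be a cutoff that equals $1$ for $r\le r_i-\frac32d$ and $0$ for $r\ge r_i-\frac54d$. For a constant $\Lambda\ge0$ and $\tau\in[0,t]$, define on the collar
$$h_\tau=(H+r_1-r)\,\zeta(r)\,f\Big(\frac{r-r_i+2d+\Lambda\tau/d_1}{d_1}\Big)\ge0,$$
and set $h_\tau=0$ elsewhere. We have $t/d_1\ll d_1\ll d$. So, up to errors smaller than any power of $t$, the last factor is $1$ for $r\le r_1$ and $0$ where $\zeta\ne1$.

We also allow a weight $\psi$ with values in $[\frac1{16},1]$, on a time interval $I\subset[0,t]$. Either $\psi\equiv1$, or there is a spherical shell, unscathed on $I$ with $|\Rm|\le1/t_*$ and enclosing $\Omega_{r_i-d}$, such that $\psi$ is smooth and independent of time, equals $1$ inside the shell, and is constant outside it. Let
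$$J_\tau(E)=\int_{\partial E}\psi\,dA_{g(\tau)}-\int_Eh_\tau\,dV_{g(\tau)},\qquad j(\tau)=\min_{E\supset\Omega_{r_-}}J_\tau(E).$$

\begin{lemma}
\label{lemma_area}
Suppose $\Omega_{r_i-d}\subset M_\tau$ for $\tau\in I$. Then $j$ is continuous on $I$ and locally Lipschitz between surgery times. For almost every $\tau$, and any minimizer $E$ with boundary $S$,
$$\Big|j'(\tau)+\int_E\partial_\tau h_\tau\Big|\lesssim e:=1+\int_S\big(|\nabla h_\tau|+|\nabla\psi|^2+|\nabla^2\psi|\big).$$
\end{lemma}

\begin{proof}
Minimizers have $|S|\lesssim1$. They do not touch $\Sigma_{r_-}$, since $h_\tau$ exceeds the mean curvature of the leaves near it. Thus $S$ is smooth. A component $E'$ of $E$ that does not contain $\Omega_{r_-}$ satisfies $\int_{E'}h_\tau\le C(r_i-r_-)|\partial E'|$, by integration along the flow lines of $X$. If $r_-$ is close to $\bar r$, deleting $E'$ lowers $J_\tau$. Filling a bounded component of the complement also lowers $J_\tau$. So $S$ is connected. As in Lemma \ref{lemma_buffer}, it stays inside $\{|y|=L/8\}$.

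Consider a surgery neck, just before or just after the surgery. Removing a long segment of its retained half from $E$ is an allowed variation. So the area of $S$ in that segment is at most that of two cross-sections. By the density estimate, $S$ misses some cross-section. Since $S$ is connected and separates $\Omega_{r_-}$ from infinity, both of which lie on the retained side, $S$ lies on the retained side. Thus minimizers stay in a region that the surgery does not change, and $j$ is continuous.

Between surgeries, $j$ is locally Lipschitz and $j'=\partial_\tau J_\tau(E)$ almost everywhere. The variation of the volume form contributes $O(1)$, by \eqref{eqn_close}. Let $A$, $H_S$ and $K_S$ be the second fundamental form, mean curvature and Gauss curvature of $S$. By the Gauss equation,
\begin{equation}
\label{eqn_dA}
\partial_\tau\int_S\psi\,dA=-\int_S\psi\Big(K_S+\tfrac12(R+|A|^2-H_S^2)\Big)dA.
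\end{equation}
Use hats for the metric $\psi g(\tau)$. Stability of $S$ gives, for every function $\phi$,
$$\frac12\int_S(\hat R+|\hat A|^2)\phi^2\,d\hat A\le\int_S\big(|\hat\nabla\phi|^2+\hat K_S\phi^2+|\nabla h_\tau|\phi^2\big)d\hat A.$$
Here $\psi\hat R=R+O(|\nabla\psi|^2+|\nabla^2\psi|)$ and $\int\hat K_S\,d\hat A\le4\pi$. Taking $\phi=1$ gives $\int_S(R+|A|^2)\lesssim e$. Taking $\phi^2=\psi$ and $\phi^2=2-\psi$ bounds $\int\psi\hat K_S\,d\hat A$ and $\int(2-\psi)\hat K_S\,d\hat A$ below by $-Ce$. Their sum is at most $8\pi$, so both are $O(e)$. Finally, $\hat K_S\,d\hat A=(K_S-\frac12\Delta_S\log\psi)\,dA$. Integration by parts shows that \eqref{eqn_dA} is $O(e)$.
\end{proof}

Now take $\psi\equiv1$. The function $|f'|$ changes by a bounded factor over a unit interval. Covering $S$ by balls of radius $d_1$ and using the density estimate gives
$$\int_S|\nabla h_\tau|\lesssim1+d_1^{-2}\int_E\zeta|f'|,\qquad\text{whereas}\qquad-\int_E\partial_\tau h_\tau\gtrsim\Lambda d_1^{-2}\int_E\zeta|f'|.$$
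For a large fixed $\Lambda$ we conclude that $j'\ge-C$.

At time $0$, replacing $E$ by $E\cap\Omega_{r_i}$ does not increase $J_0$, because $\Sigma_{r_i}$ is outward-minimizing. For $E\subset\Omega_{r_i}$, the divergence theorem gives
$$J_0(E)\ge|\Sigma_{r_-}|+\int_{E\setminus\Omega_{r_-}}(H-h_0),$$
with equality for $E=\Omega_{r_1}$. The integrand is nonnegative for $r\ge r_1$. For $r\le r_1$ it is nonpositive up to a negligible error. Hence $j(\tau)\ge J_0(\Omega_{r_1})-Ct$ for as long as $\Omega_{r_i-d}\subset M_\tau$. In particular $j$ has a fixed positive lower bound, so no surgery neck separates $\Omega_{r_i-d}$ from infinity. The estimate therefore holds up to $\tau=t$.

It follows that every surface enclosing $\Omega_{r_1}$ in $(M_t,g'(t))$ has area at least $|\Sigma_{r_1}|-Ct$. By mean convexity of the leaves, for each $r\in[r_-,r_1]$,
\begin{equation}
\label{eqn_almost}
\text{every surface enclosing $\Omega_r$ has $g'(t)$-area at least }|\Sigma_r|-Ct.
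\end{equation}

\subsection{Removing the error}
Let $E$ be a least-area enclosure of $\Omega_{r(t)}$ for $g'(t)$, and suppose that $|\partial E|<|\Sigma_{r(t)}|$. Choose a generic $r_2\in[r(t)+\frac34d,r(t)+d]$, so that $g'(t)=g_\Omega$ on $\Omega_{r_2}$. Put $\alpha(r)=|E\cap\Sigma_r|$. Applying \eqref{eqn_almost} to $E\cup\Omega_{r_2}$ gives $|\partial E\setminus\Omega_{r_2}|\ge\alpha(r_2)-Ct$. Together with the divergence theorem for $X$, this yields
\begin{equation}
\label{eqn_tilt}
\int_{\partial E\cap\Omega_{r_2}}(1-\langle\nu,X\rangle)+\int_{E\cap\Omega_{r_2}\setminus\Omega_{r(t)}}H\lesssim t.
\end{equation}
The function $B(r)=\alpha(r_2)+|\partial E\cap\Omega_{r_2}\setminus\Omega_r|$ is nonincreasing. By \eqref{eqn_tilt} and the divergence theorem, $\alpha=B+O(t)$ almost everywhere. The volume term in \eqref{eqn_tilt} then gives $B\lesssim t/d$ for $r\ge r(t)+d/8$.

By mean convexity, $E\not\subset\Omega_{r_2}$. Being connected, $E$ meets the leaves near $r(t)+d/2$, and by the bound on $B$ it does not contain them. So $\partial E$ meets them. The density estimate gives $B\gtrsim d^2\gg t$ on the interval $[r(t)+d/8,r(t)+3d/8]$. On that interval the isoperimetric inequality of the leaves gives
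$$\operatorname{length}(\partial E\cap\Sigma_r)\gtrsim B(r)^{1/2}\quad\text{for almost every }r.$$

Divide the interval into $n\approx C\log(1/d)$ equal parts. On one of them, say $I$, the function $B$ drops by at most a factor $2$. Let $B_I$ be its supremum there. The tangential gradient of $r$ on $\partial E$ has square $\lesssim1-\langle\nu,X\rangle$. So the coarea formula, the Cauchy--Schwarz inequality and \eqref{eqn_tilt} give
$$(d/n)^2B_I\lesssim\Big(\int_I\operatorname{length}(\partial E\cap\Sigma_r)\,dr\Big)^2\lesssim tB_I.$$
This is impossible for small $t$, since $d^2/t=t^{-2\sigma}$. Hence $\Sigma_{r(t)}$ is outward-minimizing, and Proposition \ref{prop_adm} is proved. \qed

\section{Regularity from small total scalar curvature}
\label{sec_reg}

We write $\Gamma$ for the Christoffel symbols in the given chart. The first lemma says that if little scalar curvature is present at time $s$, then the flow was nearly flat well before time $s$.

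\begin{lemma}
\label{lemma_back}
There are universal positive constants $A,N,\epsilon$ with the following property. Let $t_*\le t\le s/16$, $s\le\ell^2$ and $\lambda=\sqrt s$. Suppose a coordinate ball $B=B(x,A\lambda)$ is unscathed on $[s/4,s]$, and that there the metric is nearly Euclidean and $|\Rm|\le1/s$. Put
$$\omega(x)=\Big(\frac st\Big)^N\Big(\frac1\lambda\int_BR(\cdot,s)\,dV\Big)^{1/2}.$$
If $\omega(x)\le\epsilon$, then a neighborhood of $x$ is unscathed on $[t,s]$. At $x$, for times in $[t,s/4]$ and $j\le2$,
\begin{equation}
\label{eqn_back}
|\nabla^j\Rm|\le\omega\lambda^{-2-j},\qquad|\nabla^jR|\le\omega^2\lambda^{-2-j}.
\end{equation}
During $[t,s/4]$ the metric at $x$ changes by $O(\omega)$, and $\Gamma$ changes by $O(\omega/\lambda)$.
\end{lemma}

\begin{proof}
Rescale so that $s=1$, and let $\mu=\int_BR(\cdot,1)\,dV$. First let $t=1/16$. Suppose that a large concentric ball is unscathed on $[\tau,1]$, with $|\Rm|\le1$ and $\delta/2\le g\le2\delta$. This holds for $\tau=1/4$. By Theorem \ref{thm_RF}(ii), a slightly smaller ball is unscathed on $[\tau-\eta,1]$ with universally bounded curvature, where $\eta>0$ is universal.

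On this region we have $\partial_\tau R=\Delta R+2|\Ric|^2$ and $R\ge0$. Duhamel's formula and the interior lower bound for the Dirichlet heat kernel give, on a slightly smaller ball $B'$,
$$\sup_{\tau-3\eta/4\le\tau'\le1/2}\int_{B'}R(\cdot,\tau')+\int_{\tau-3\eta/4}^{1/2}\int_{B'}|\Ric|^2\le C\mu.$$
The Ricci tensor solves a linear parabolic system whose coefficients are controlled by Shi's estimates, and it determines $\Rm$. Interior estimates therefore give $|\nabla^j\Rm|\le C_j\mu^{1/2}$ for all $j$. The equation for $R$ then gives $|\nabla^jR|\le C_j\mu$. Both hold on a slightly smaller ball for times in $[\tau-\eta/2,1/4]$. If $\mu$ is small, our supposition thus holds with $\tau-\eta/2$ in place of $\tau$. A bounded number of steps reaches time $1/16$.

For smaller $t$, repeat this at the times $1/4,1/16,\dots$, stopping at $t$. The losses of radius form a geometric series. At each repetition the normalized integral of $R$ grows by at most a universal factor. These factors, and those from rescaling, are absorbed by $(s/t)^N$.
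\end{proof}

We take the same $N\ge1$ in Lemmas \ref{lemma_conf} and \ref{lemma_back}. By Fubini's theorem, if $U'$ is the $A\lambda$-neighborhood of a set $U$, then
\begin{equation}
\label{eqn_fubini}
\lambda^{-2}\int_U\omega^2\lesssim(s/t)^{2N}\int_{U'}R(\cdot,s).
\end{equation}

\begin{lemma}
\label{lemma_splice}
Suppose Lemma \ref{lemma_back} applies, with $\omega\le\epsilon$, at every point of an open set. Let $0\le\chi\le1$ be smooth there, with $|\nabla\chi|\le1/\lambda$. Then $\tilde g=\chi g(s/4)+(1-\chi)g(t)$ satisfies
$$R(\tilde g)\ge-C\big(\omega^2\lambda^{-2}+\omega|\nabla^2\chi|\big),$$
where $\nabla$ is the connection of $g(s/4)$.
\end{lemma}

\begin{proof}
Let $k=g(t)-g(s/4)=2\int_t^{s/4}\Ric\,d\tau$. By \eqref{eqn_back}, $|\nabla^jk|\lesssim\omega\lambda^{-j}$ for $j\le2$. The contracted Bianchi identity gives the better estimate
$$\Div k-d\tr k=-\int_t^{s/4}dR\,d\tau+O(\omega^2/\lambda)=O(\omega^2/\lambda).$$
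The linearization of scalar curvature is $\Div\Div k-\Delta\tr k-\langle\Ric,k\rangle$, and the remainder is $O(|k||\nabla^2k|+|\nabla k|^2+|k|^2|\Rm|)$. Apply this to $k$ and to $(1-\chi)k$:
\begin{align*}
R(\tilde g)&-\chi R(g(s/4))-(1-\chi)R(g(t))\\
&=-2\langle\nabla\chi,\Div k-d\tr k\rangle+O\big(\omega|\nabla^2\chi|+\omega^2\lambda^{-2}\big).
\end{align*}
Since $R(g(s/4))$ and $R(g(t))$ are nonnegative, the lemma follows.
\end{proof}

We use this on spherical shells, with $\chi$ increasing from $0$ to $1$. Joining the inside of the shell in $(M_t,g'(t))$ to the outside in $(M_{s/4},g(s/4))$ gives an AF $\R^3$, which we call the \emph{splice}. Its mass is $\madm(g(s/4))$.

Next we show that the flow is globally nearly Euclidean after a time that depends only on the mass.

\begin{lemma}
\label{lemma_top}
There is a power of four $T\ge16$, independent of $i$, with the following property. If $\ell$ and then $L$ are large, all of $M_{\ell^2}$ is unscathed on $[T/16,\ell^2]$. It has a global chart $x\in\R^3$ in which, for $\tau$ in this interval,
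$$|g(\tau)-\delta|\le\tfrac1{50},\qquad|\Rm|\le\tfrac1{4\tau},\qquad|\Gamma|+|\partial\Gamma|\lesssim1.$$
Moreover $\int R(\cdot,T)\lesssim1$, and $\|\Gamma\|_{L^2(B)}\lesssim\log\rho$ on every coordinate ball $B$ of radius $\rho\in[2,\ell^{1/2}]$.
\end{lemma}

\begin{proof}
On a slice $M_\tau$ solve $-8\Delta w+Rw=0$ with $w\to1$ at infinity. The positive mass theorem \cite{SY} for $w^4g(\tau)$, together with \eqref{eqn_mass}, gives
\begin{equation}
\label{eqn_PMT}
\int\big(8|\nabla w|^2+Rw^2\big)\le16\pi\madm(g(\tau))\lesssim1.
\end{equation}

\emph{The final time.} Keep $g$ fixed, let $\ell\to\infty$, and rescale the flows by $\ell^{-2}$. At the final time the left side of \eqref{eqn_PMT} tends to $0$. Take a base point $z$ at a large fixed rescaled radius in the region $|y|\ge A_1\ell$. The Sobolev inequality on the exterior shows that $w\to1$ in $L^2$ near $z$. By the Poincar\'e inequality, the same holds on any ball that is joined to $z$ by a bounded chain of balls of bounded geometry. On such a ball $\int R\to0$.

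We claim that $R$ is uniformly bounded on $B(z,D)$ for each $D$. Let $Q\ge1$ be the threshold given by Theorem \ref{thm_RF}(iii) for $B(z,D+1)$, chosen also to exceed $R(z)$. Suppose that $z'\in B(z,D)$ is a closest point to $z$ at which $R=2Q$. The gradient estimate gives $R\le4Q$ within a definite distance of a minimizing geodesic from $z$ to $z'$, and $R\ge Q$ on a ball of definite size about $z'$. So $\Rm$ is bounded near the geodesic. Volume comparison, starting from $z$, shows that the balls along it are noncollapsed. This contradicts $\int R\to0$ near $z'$, and proves the claim.

By Theorem \ref{thm_RF}(ii), a subsequence converges smoothly on backward parabolic neighborhoods. The final slice of the limit is complete and has $R=0$. By the strong maximum principle, the limit is flat. It has Euclidean volume growth, so it is $\R^3$. Repeated use of (ii) extends the convergence to the time interval $[1/8,1]$.

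At a large rescaled radius, the limit metric is close to $\delta$, with derivatives, in the rescaled coordinates $y$. There its flat coordinates are close to a rigid motion of these, and the two can be patched. So for large $\ell$ we have a global chart $x$ in which, during $[\ell^2/4,\ell^2]$, we have $|g-\delta|\le\frac1{100}$, $|\Rm|\le1/(4\ell^2)$, and $|\partial^jg|\lesssim\ell^{-j}$ for $j=1,2$.

\emph{Descent to time $T$.} Suppose that the whole slice is unscathed on $[s/4,s]$, with $s\ge1$, and is nearly Euclidean with $|\Rm|\le1/s$. By \eqref{eqn_PMT} and the Sobolev inequality, the set $\{w<1/2\}$ at time $s$ has volume $\lesssim1$. Hence $\int R(\cdot,s)\lesssim1$. In Lemma \ref{lemma_back}, with $t=s/16$, we get
$$\omega\lesssim\lambda^{-1/2},\qquad\|\omega/\lambda\|_{L^2}\lesssim1.$$
We can therefore pass from $s$ to $s/4$ as long as $s\ge T$, for a large fixed $T$. The changes of $g$, $\Gamma$ and $\partial\Gamma$ are summable, and the total change of $g$ is at most $\frac1{100}$. On a ball of radius $\rho$, the change of $\Gamma$ at scale $\lambda$ has $L^2$ norm $\lesssim\min\{1,(\rho/\lambda)^{3/2}\}$. These bounds sum to $O(\log\rho)$.
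\end{proof}

\section{Uniform estimates outside a compact set}
\label{sec_ind}

We first center the chart at $\Omega$. Fix a point $z_0\in\Sigma_{r_-}$, and assume $t_0\le1$.

\begin{lemma}
\label{lemma_center}
After a translation of $x$, there is $\rho_*\lesssim1$ with the following property. If $\rho\ge\rho_*$ and the sphere $\{|x|=\rho\}$ is unscathed on $[\tau,T]$, where $\tau\le t_0$, then this sphere encloses $z_0$ in $M_\tau$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma_back} with $(s,t)=(T,t_0)$. Since $\int R(\cdot,T)\lesssim1$, the set where $\omega$ exceeds a small fixed constant is covered by boundedly many balls of bounded radius. By merging them we may take them disjoint. Their complement is unscathed on $[t_0,T]$ and has $R<c_0$ at time $t_0$. By \eqref{eqn_collar}, the point $z_0$ is enclosed at time $t_0$ by the boundary of one of the balls. Move the center of that ball to the origin, and take $\rho_*$ larger than its radius.

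A surgery does not change on which side of an unscathed sphere an unscathed point of $M_\tau$ lies. Applying this on $[t_0,T]$ and then on $[\tau,t_0]$ proves the lemma.
\end{proof}

We enlarge $\rho_*$ so that it exceeds $2$, $A\sqrt T$, the masses, and the radius required in Lemma \ref{lemma_buffer}. If a sphere as in Lemma \ref{lemma_center} misses the collar in \eqref{eqn_collar} at time $\tau$, then it encloses $\Omega_{r_i-d(\tau)}$.

To modify the outside of a thin shell, we need a stronger form of the outward-minimizing property.

\begin{definition}
There is a \textbf{margin} at $(\tau,\rho,\theta)$ if the sphere $\{|x|=\rho\}$ is unscathed on $[\tau,T]$ and encloses $\Omega_{r_i-d(\tau)}$, and $\Sigma_{r(\tau)}$ is outward-minimizing for $g'(\tau)$ even when area outside this sphere is counted with weight $\theta$.
\end{definition}

\begin{lemma}
\label{lemma_cut}
Suppose there is a margin at $(\tau,\rho,\theta)$, with $\theta\le1/8$. Let $\rho'>\rho$, and suppose that $\{\rho\le|x|\le\rho'\}$ is unscathed on $[\tau,T]$ and nearly Euclidean at time $\tau$. Replace the outside of $\{|x|=\rho'\}$ in $(M_\tau,g'(\tau))$ by $\{x\in\R^3:|x|\ge\rho'\}$, with any metric that is at least $\delta/2$. Then $\Sigma_{r(\tau)}$ remains outward-minimizing.
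\end{lemma}

\begin{proof}
Given a bounded enclosing set $E$, intersect it with the inside of $\{|x|=\rho'\}$. By radial projection, the new boundary on this sphere has Euclidean area at most that of the discarded part of $\partial E$. So the weighted area of the truncated set is at most the area of $\partial E$. Now use the margin.
\end{proof}

Fix the universal exponents
\begin{equation}
\label{eqn_exp}
b=\frac1{16N},\qquad q=\frac b{16N},\qquad\sigma=\frac q{16N},\qquad\beta=\frac q4.
\end{equation}

\begin{prop}
\label{prop_ind}
After passing to a subsequence, there are a power of four $s_0\le t_0$ and a radius $\rho_0$, independent of $i$, with the following property. For each power of four $s\in[4t_i,s_0]$ there are $\rho_s\in[\rho_0,2\rho_0]$ and $\theta_s\in[\frac1{16},\frac18]$ such that:
\begin{enumerate}[\upshape(1)]
\item $\{|x|\ge\rho_s\}$ is unscathed and nearly Euclidean on $[s/4,\ell^2]$, and has $|\Rm|\le1/s$ on $[s/4,s]$;
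\item $\int_{|x|\ge\rho_s}R(\cdot,s)\,dV\le s^{1/2+\beta}$;
\item there is a margin at $(s/4,\rho_s,\theta_s)$.
\end{enumerate}
\end{prop}

\begin{proof}
We first start the induction at an arbitrary small $s_0$, with $\rho_0$ depending on $s_0$. The constants in the inductive step will depend on neither $s_0$ nor $\rho_0$, so that $s_0$ can be chosen to suit that step.

\medskip
\emph{The base case.} Let $\eta>0$ be small. Choose $t\le t_0$ with $d(t)\le\eta$, and then $\eta'>0$ very small in terms of $\eta$ and $t$. Since $\int R(\cdot,T)\lesssim1$, there is $\rho=16^j\rho_*$, with $0\le j\lesssim1/\eta'$, such that
$$\int_{\rho\le|x|\le16\rho}R(\cdot,T)\le\eta'.$$
We pass to a subsequence on which $\rho$ is constant. By Lemma \ref{lemma_back}, the region $\{2\rho\le|x|\le15\rho\}$ is unscathed and nearly Euclidean on $[t,T]$, and has $R<c_0$ at time $t$. It therefore encloses $\Omega_{r_i-d(t)}$.

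Splice the times $t$ and $T/4$ across $\{8\rho\le|x|\le9\rho\}$. Here
$$\|\nabla^2\chi\|_{L^2}\lesssim\rho^{-1/2}+\rho^{-1}\log\rho\lesssim1.$$
By Lemma \ref{lemma_splice} and \eqref{eqn_fubini}, if $\eta'$ is small then the splice has $R\ge-F$, where $\sup F\le1$ and $\int F\le\eta$.

Suppose that $\int_{|x|\ge11\rho}R(\cdot,T/4)>C_1\eta$. Choose $P\le R(\cdot,T/4)$, supported in $\{|x|\ge10\rho\}$, with $\int P=C_1\eta$. Apply Lemma \ref{lemma_conf} with inner radius $6\rho$ and $W=\rho$. By Proposition \ref{prop_adm} and Lemma \ref{lemma_buffer}, the result is an admissible extension of $\Omega_{r(t)}$. Its mass is at most $\madm(g(T/4))+C\eta-cC_1\eta$. For a large fixed $C_1$ this contradicts \eqref{eqn_excess}. Hence
$$\int_{|x|\ge11\rho}R(\cdot,T/4)\lesssim\eta.$$

Now apply Lemma \ref{lemma_back} on $\{|x|\ge12\rho\}$, from time $T/4$ down to time $s_0/4$. Taking $\eta$ small in terms of $s_0$ makes $\omega$ as small as we please in $L^\infty$ and $L^2$. This gives (1) and (2) for $s=s_0$. We arrange that during $[s_0/4,T/16]$ the metric changes by at most $\frac1{100}$, that $\Gamma$ changes by at most $1$ in $L^\infty$ and $L^2$, and that $R<c_0$. Lemma \ref{lemma_buffer} then gives (3), with $\rho_0=40\rho$ and $\theta_{s_0}=\frac1{16}$.

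\medskip
\emph{The inductive step.} Assume (1)--(3) for $s\ge16t_i$ and for the preceding scales. Write $\lambda=\sqrt s$, $\rho=\rho_s$ and $\theta=\theta_s$. We prove (1)--(3) for $s/4$ with
$$\rho_{s/4}=(1+3\lambda^\sigma)\rho,\qquad\theta_{s/4}=\theta+\lambda^b.$$
These stay in the required ranges if $s_0$ is small.

\medskip
\emph{Step 1: proof of \textup{(1)}.} Apply Lemma \ref{lemma_back} down to time $s/16$, on $\{|x|\ge\rho+A\lambda\}$. Denote the corresponding function by $\omega_s$. By (2) and \eqref{eqn_fubini},
\begin{equation}
\label{eqn_level}
\omega_s\lesssim\lambda^\beta,\qquad\int\omega_s^2\lesssim\lambda^{3+2\beta}.
\end{equation}
The changes of the metric over all scales sum to at most $\frac1{100}$ if $s_0$ is small. This proves (1). Summing the changes of $\Gamma$ over the preceding scales, and using Lemma \ref{lemma_top}, we also get
\begin{equation}
\label{eqn_Gamma}
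|\Gamma|\lesssim\lambda^{-1},\qquad\|\Gamma\|_{L^2}\lesssim\log\rho\qquad\text{on }\{\rho\le|x|\le2\rho\}\text{ at time }s/4.
\end{equation}

\medskip
\emph{Step 2: a shell that is regular much earlier.} Let $W=\rho\lambda^b$ and $t=s^{1+q}$, so that $t_*\le t\le s/16$. The region $\{\rho\le|x|\le(1+\lambda^\sigma)\rho\}$ contains about $\lambda^{\sigma-b}/10$ disjoint shells of width $10W$. By (2), one of them carries an integral of $R(\cdot,s)$ that is $\lesssim\lambda^{1+b-\sigma}$. Let $a_0$ be its inner radius, and put $a_k=a_0+kW$.

Apply Lemma \ref{lemma_back} down to time $t$. Since $(s/t)^N=\lambda^{-b/8}$, on $Z=\{a_1\le|x|\le a_9\}$ we have
\begin{equation}
\label{eqn_shell}
\omega\lesssim\lambda^{b/4},\qquad\lambda^{-2}\int_Z\omega^2\lesssim\lambda^{1+b/2}.
\end{equation}
So $Z$ is unscathed on $[t,T]$. For $\tau\in[t,s/4]$ it is nearly Euclidean, with $|\Gamma|\lesssim\lambda^{-1}$ and $\int_ZR(\cdot,\tau)\lesssim\lambda$.

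If the collar in \eqref{eqn_collar} met $\{|x|=a_{3/2}\}$ at time $\tau$, it would contribute $\gtrsim\lambda^{3b}$ to the last integral. Hence this sphere encloses $\Omega_{r_i-d(\tau)}$.

\medskip
\emph{Step 3: proof of \textup{(3)}.} We show that there is a margin at $(\tau,a_6,\theta+\lambda^b)$ for every $\tau\in[t,s/4]$. Let $\psi$ be a radial weight that decreases from $1$ to $\theta$ between the radii $a_2$ and $a_3$. Let $\psi'$ decrease from $1$ to $\theta+\lambda^b$ between $a_5$ and $a_6$. Then $\psi\le\psi'$ everywhere, and $\psi\le\psi'-\lambda^b$ outside $\{|x|=a_3\}$.

Let $A_\psi(\tau)$ be the least $\psi$-weighted $g'(\tau)$-area of a surface enclosing $\Omega_{r(\tau)}$. By (3), $A_\psi(s/4)\ge|\Sigma_{r(s/4)}|$. We transfer this bound to earlier times by Lemma \ref{lemma_area}, using the potential $h$ built from the time $s/4$, with $\Lambda=0$. We have
$$|\nabla h|+|\nabla\psi|^2+|\nabla^2\psi|\lesssim\lambda^{-1-b},$$
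so $j$ varies by $O(\lambda^{1-b})$ on $[t,s/4]$. Moreover,
$$A_\psi(\tau)=j(\tau)+\int h\,dV_{g_\Omega}+O(d(s)).$$
One inequality holds because the integral of $h$ outside $\Omega_{r(\tau)}$ is $O(d(s))$. For the other, replace a minimizer $E$ of $J_\tau$ by $E\cup\Omega_{r(\tau)}$. By the divergence theorem, this increases the area by at most
$$\int_{\Omega_{r(\tau)}\setminus E}H\le\int_{M_\tau\setminus E}h+O(d(s)).$$
The metrics $g(\tau)$ and $g'(\tau)$ differ only by $O(s)$. We conclude that
$$A_\psi(\tau)\ge|\Sigma_{r(\tau)}|-C\lambda^{1-b}.$$

Let $S$ minimize $\psi'$-weighted area among surfaces enclosing $\Omega_{r(\tau)}$ at time $\tau$. It is connected. If $S$ lies inside $\{|x|=a_4\}$, its weighted area is its area, which is at least $|\Sigma_{r(\tau)}|$ by Proposition \ref{prop_adm}. Otherwise $S$ has area $\gtrsim\lambda^{2b}$ outside $\{|x|=a_3\}$. This follows from the density estimate if $S$ meets $\{|x|=a_4\}$, and from the bound on $A_\psi$ if $S$ lies outside that sphere. The $\psi'$-weighted area of $S$ is then at least
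$$A_\psi(\tau)+c\lambda^{3b}>|\Sigma_{r(\tau)}|.$$
This gives the margin. The case $\tau=s/16$ implies (3).

\medskip
\emph{Step 4: proof of \textup{(2)}.} By \eqref{eqn_shell}, the region $\{a_8<|x|<a_9\}$ contains a shell $Z'$ of width $\rho\lambda^{1/4}$ with
$$\lambda^{-2}\int_{Z'}\omega^2\lesssim\lambda^{5/4-b/2}.$$
Splice the times $t$ and $s/4$ across $Z'$. By \eqref{eqn_Gamma},
$$\|\nabla^2\chi\|_{L^2}\lesssim\rho^{-1/2}\lambda^{-3/8}+\lambda^{-1/4}\rho^{-1}\log\rho\lesssim\lambda^{-3/8}.$$
By Lemma \ref{lemma_splice}, the splice has $R\ge-F$, where $F$ is supported near $Z'$, $\sup F\lesssim\lambda^{-2}$, and
$$\int F\lesssim\lambda^{5/4-b/2}+\lambda^{13/8-b/4}\lambda^{-3/8}\lesssim\lambda^{5/4-b/2}.$$

Suppose that (2) fails for $s/4$. Choose $P\le R(\cdot,s/4)$, supported in $\{|x|\ge(1+2\lambda^\sigma)\rho\}$, with $\int P=(\lambda/2)^{1+2\beta}$. We have $\sup P\lesssim\lambda^{-2}$. For small $\lambda$, Lemma \ref{lemma_conf} applies with inner radius $a_7$ and width $W$. By Step 3 with $\tau=t$, and Lemma \ref{lemma_cut}, it produces an admissible extension of $\Omega_{r(t)}$. Comparing its mass with \eqref{eqn_excess} gives
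$$\lambda^{N\sigma}\lambda^{1+2\beta}\lesssim d(t)+\lambda^{-Nb}\lambda^{5/4-b/2}\lesssim\lambda^{1+q-4\sigma}.$$
By \eqref{eqn_exp}, $N\sigma+2\beta<q-4\sigma$. This is a contradiction if $s_0$ is small.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}
\label{sec_proof}

Write $m=m_B(\Omega_{\bar r})$ and $\hat g_i=g'(t_i)$. Since $r(t_i)\ge\bar r$, these are admissible extensions of $\Omega_{\bar r}$. By \eqref{eqn_slice}, $\madm(\hat g_i)\to m$.

\subsection{The limit}
Let $\rho=3\rho_0$ and $D=\{|x|\ge\rho\}$. Fix $p$ with $3<p<3/(1-\beta)$. By \eqref{eqn_level},
$$\|\omega_s/\lambda\|_{L^p(D)}^p\lesssim\lambda^{3-(1-\beta)p}.$$
So for $\tau\in[t_i,s_0/4]$, the change of the metric on $D$ between the times $t_i$ and $\tau$ is bounded in $W^{1,p}_{\rm loc}$ by a positive power of $\tau$, uniformly in $i$. For each fixed $\tau$, the metrics $g(\tau)$ are bounded in $C^2(D)$, by \eqref{eqn_back} and Lemma \ref{lemma_top}. Hence a subsequence of the $\hat g_i$ converges strongly in $W^{1,p}_{\rm loc}(D)$ to a nearly Euclidean metric $g_\infty$.

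By Proposition \ref{prop_ind}(3) and Lemma \ref{lemma_cut}, we have:
\begin{itemize}
\item[($*$)] Every smooth AF metric with $R\ge0$ that equals $\hat g_i$ off $D$, and is at least $\delta/2$ on $D$, is an admissible extension of $\Omega_{\bar r}$.
\end{itemize}

\subsection{Conformal corrections}
The density $\cR(g)=R(g)\sqrt{\det g}$ is the divergence of an expression linear in $\partial g$, plus an expression quadratic in $\partial g$. Since $p>3$, it defines a smooth map from $W^{1,p}_{\rm loc}$ metrics to $W^{-1,p}_{\rm loc}$. Multiplication by a $W^{1,p}$ function is bounded on $W^{-1,p}$.

Let $\tilde g$ be a smooth AF metric that equals $\hat g_i$ inside $\{|x|=2\rho\}$, satisfies $\frac23\delta\le\tilde g\le2\delta$ on $D$, and is close to $g_\infty$ in $W^{1,p}_{\rm loc}$. Let $Q$ be a smooth density, supported in a fixed compact subset of $\{|x|>2\rho\}$, with $\cR(\tilde g)\ge Q$. Consider the problem
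\begin{equation}
\label{eqn_w}
8\sqrt{\det\tilde g}\,\Delta_{\tilde g}w=Qw\ \text{ on }D,\qquad w|_{\partial D}=1,\qquad w\to1+\kappa\ \text{ at infinity}.
\end{equation}
Let $G$ and $u$ be as in the proof of Lemma \ref{lemma_conf}, with $G$ now acting on densities. Then \eqref{eqn_w} reads $w=1+\kappa u-\frac18G(Qw)$. If $\eta=|\kappa|+\|Q\|_{W^{-1,p}}$ is small, local $W^{1,p}$ estimates and a Neumann series give a smooth solution, with
\begin{equation}
\label{eqn_expand}
\begin{aligned}
w&=1+\kappa u-\tfrac18GQ+O(\eta^2)\quad\text{uniformly on }D,\\
\flux(w)&=\kappa\flux(u)+\tfrac18\langle Q,u\rangle+O(\eta^2).
\end{aligned}
\end{equation}
The constants may depend on the fixed compact set. We have $R(w^4\tilde g)\ge0$.

Suppose that $w<1$ on $S=\{|x|=2\rho\}$. Then $w$ can be smoothed between $\partial D$ and $S$ and extended inward, exactly as in the proof of Lemma \ref{lemma_conf}, with an arbitrarily small change of mass. By ($*$), this gives an admissible extension of $\Omega_{\bar r}$.

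Finally, $G$, $u$ and $\flux(u)$ converge to the corresponding objects for $g_\infty$ as $\tilde g\to g_\infty$ in $W^{1,p}_{\rm loc}$. This follows from local estimates and the uniform decay of Green's functions. From now on $G$ and $u$ refer to $g_\infty$.

\subsection{The static potential}
Let $k$ be a smooth symmetric tensor with compact support in $\{|x|>2\rho\}$, and let $\kappa\in\R$. Write $\cR'k$ for the derivative of $\cR$ at $g_\infty$ in the direction $k$. Put
$$v=\kappa u-\tfrac18G(\cR'k),\qquad m'=2\kappa m-\frac{\kappa}{2\pi}\flux(u)-\frac1{16\pi}\langle\cR'k,u\rangle.$$

We claim that $v<0$ on $S$ and $m'<0$ cannot hold together. Suppose they do. Solve \eqref{eqn_w} with $\tilde g=\hat g_i+\epsilon k$ and $Q=\cR(\tilde g)-\cR(\hat g_i)$, and with $\epsilon\kappa$ in place of $\kappa$. By \eqref{eqn_expand} and \eqref{eqn_mass},
$$w|_S=1+\epsilon(v+o(1)),\qquad\madm(w^4\tilde g)=\madm(\hat g_i)+\epsilon(m'+o(1)),$$
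where $o(1)\to0$ as $\epsilon\to0$ and $i\to\infty$ jointly. Fixing a small $\epsilon>0$ and letting $i\to\infty$ gives admissible extensions of mass less than $m$. This proves the claim.

The pairs $(v|_S,m')$ thus form a linear subspace of $C^0(S)\times\R$ that misses the open negative cone. By the Hahn--Banach theorem, there are a measure $\mu\ge0$ on $S$ and a number $a\ge0$, not both zero, such that $am'+\int v\,d\mu=0$ for all $(k,\kappa)$. Taking $k=0$ gives
\begin{equation}
\label{eqn_scale}
a\Big(2m-\frac{\flux(u)}{2\pi}\Big)+\int u\,d\mu=0.
\end{equation}
Since $u>0$ on $S$, we have $a>0$. Normalize so that $a=1$, and put
$$V=u+2\pi G\mu.$$
On $\{|x|>2\rho\}$ this function is positive and harmonic, and $V=1+O(|x|^{-1})$ at infinity. By \eqref{eqn_scale},
\begin{equation}
\label{eqn_flux}
\flux(V)=\flux(u)-2\pi\int u\,d\mu=4\pi m.
\end{equation}
Taking $\kappa=0$ gives $\langle\cR'k,V\rangle=0$ for all $k$. In the sense of distributions, this says
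$$\nabla^2V-(\Delta V)g_\infty-V\Ric+\tfrac12VRg_\infty=0.$$
Since $\Delta V=0$, the trace gives $R=0$. Hence $\nabla^2V=V\Ric$.

\subsection{Regularity and mass}
Harmonic functions of a $W^{1,p}$ metric lie in $W^{2,p}_{\rm loc}$. So $\Ric\in L^p_{\rm loc}$, and harmonic charts are $W^{2,p}$-compatible with $x$. In such charts the static equations form an elliptic system, and the usual bootstrap shows that $g_\infty$ and $V$ are smooth.

For a static vacuum metric, Anderson's estimate \cite{An1} bounds $|\Rm|$ by a constant times the inverse square of the distance to the boundary or to the zero set of $V$. So $|\Rm|=O(|x|^{-2})$. Since $g_\infty$ is nearly Euclidean, it has bounded geometry at the scale $|x|$. Elliptic estimates applied to $V-1=O(|x|^{-1})$ now give $|\nabla^j\Rm|=O(|x|^{-3-j})$ for all $j$. An end with faster than quadratic curvature decay and Euclidean volume growth is asymptotically locally Euclidean \cite[Theorem 1.1]{BKN}. Our end is simply connected, so with this decay it is AF of every order less than $1$.

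In AF coordinates $y$, equation \eqref{eqn_flux} gives $V=1-m/|y|+O_2(|y|^{-3/2})$. The Ricci formula for the ADM mass \cite{MT} yields
$$\madm(g_\infty)=-\frac1{8\pi}\lim_{a\to\infty}\int_{|y|=a}\Ric(y,\nu)=-\frac1{8\pi}\lim_{a\to\infty}\int_{|y|=a}\frac{\nabla^2V(y,\nu)}V=m.$$

\subsection{Smooth convergence}
Approximate the map $x$ on $\{|x|>2\rho\}$ by maps that are smooth in the harmonic atlas, both in $W^{2,p}_{\rm loc}$ and in the fine $C^1$ topology. Pushing $g_\infty$ forward gives smooth metrics $\bar g_i$ on $\{|x|\ge3\rho\}$. They are isometric to exterior regions of $g_\infty$, they satisfy $\frac23\delta\le\bar g_i\le2\delta$, and they converge to $g_\infty$ in $W^{1,p}_{\rm loc}$.

Let $\chi$ increase from $0$ to $1$ across $\{3\rho\le|x|\le4\rho\}$, and put
$$\tilde g_i=(1-\chi)\hat g_i+\chi\bar g_i,\qquad Q_i=\cR(\tilde g_i)-(1-\chi)\cR(\hat g_i).$$
Since $g_\infty$ is scalar-flat, $Q_i$ is supported in this annulus and tends to $0$ in $W^{-1,p}$. Solve \eqref{eqn_w} with $\kappa=-\|Q_i\|_{W^{-1,p}}^{1/2}-1/i$. By \eqref{eqn_expand}, the solutions satisfy $w_i<1$ on $S$, $w_i\to1$ uniformly, and $\flux(w_i)\to0$.

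After smoothing near $\partial D$ we obtain admissible extensions $g_i$ of $\Omega_{\bar r}$. By \eqref{eqn_mass}, their masses tend to $\madm(g_\infty)=m$. The $w_i$ are harmonic outside the annulus. So (a) and (b) hold with $\cE=\{|x|>5\rho\}$, given the harmonic atlas of $g_\infty$. \qed

\begin{proof}[Proof of Corollary \ref{cor_data}]
Fix $0<\xi_2<\xi_1<1$. A small superharmonic conformal change, equal to $1$ on the boundary, makes the scalar curvature of the given ball positive and keeps its boundary mean curvature above $\xi_1H$. Attach the collar
$$H_r^{-2}dr^2+e^r\gamma,\qquad H_r=\xi_1e^{-Kr}H,\qquad0\le r\le\frac{\log(\xi_1/\xi_2)}{K-1/2}.$$
Its leaves have mean curvature $H_r$. If $K_\gamma$ is the Gauss curvature of $\gamma$, its scalar curvature is
$$2e^{-r}\big(K_\gamma-H\Delta_\gamma H^{-1}\big)+\big(2K-\tfrac32\big)H_r^2,$$
which is positive for large $K$. The mean curvature drops strictly across $r=0$. So the corner can be smoothed in an arbitrarily small neighborhood while keeping $R>0$ \cite{BH}. After scaling the metric by $e^{-r}$, the leaf at $r$ has boundary data $(\gamma,\xi_1e^{(1/2-K)r}H)$. Apply Theorem \ref{thm_main}. Then shrink the smoothing neighborhood, and let $\xi_2\to0$ and $\xi_1\to1$, along sequences.
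\end{proof}

\begin{remark}
Differentiability at $\bar r$ was used only to obtain \eqref{eqn_lip} and the convergence $m_B(\Omega_{r_i})\to m_B(\Omega_{\bar r})$. It therefore suffices that $m_B(\Omega_r)-m_B(\Omega_{\bar r})=O(|r-\bar r|)$. We do not know whether the conclusion of Theorem \ref{thm_main} holds for every $r$.
\end{remark}

\end{document}
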